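\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\title{\bf A New Upper Bound\\ for Ramsey Numbers $R(3,k)$ with Large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that
$$R(3,k)\le \frac{k^2}{\ln k+10^{-9}\ln\ln\ln k}$$
for all sufficiently large $k$. The best previous bounds, due to Shearer,
have denominator $\ln k-O(1)$. The result follows from a new lower bound
on the independence number of triangle-free graphs of given maximum degree.
We first obtain such a bound for graphs of large girth, and then reduce the
general case to it by optimizing over vertex weights.
No computations are used. The known bounds for small $k$ are not improved.
\end{abstract}

\section{Definitions and Preliminaries}

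Graphs are finite and simple. We write $N(v)$ for the neighborhood of a
vertex $v$, $N[v]$ for $N(v)\cup\{v\}$, and $\alpha(G)$ for the independence
number of $G$. The Ramsey number $R(3,k)$ is the least $n$ such that all
triangle-free graphs on $n$ vertices have $\alpha(G)\ge k$.
For an independent set $I$, let $G_I$ be obtained from $G$ by deleting $I$
and all neighbors of its vertices. Then $\alpha(G)\ge |I|+\alpha(G_I)$.

Given weights $w_v\ge0$ on the vertices, put $w(X)=\sum_{x\in X}w_x$ and
$\Lambda_v=w(N(v))$. Shearer's function \cite{Sh1}
$$f(x)=\frac{1-x+x\ln x}{(x-1)^2},\qquad f(0)=1,\quad f(1)=1/2,$$
is positive and decreasing, and satisfies $f(x)\ge(\ln x-1)/x$.
Martinsson and Steiner showed that a triangle-free graph with positive
weights has a random independent set containing each $v$ with probability
at least $f(\Lambda_v/w_v)$. We need only the sum of these inequalities.

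\begin{thm}[\cite{MS}]\label{ms}
If $G$ is triangle-free and all $w_v$ are positive, then
$\alpha(G)\ge\sum_v f(\Lambda_v/w_v)$.
\end{thm}

We will combine it with the following bounds, valid for $0<w\le e^{-3}$,
$\Lambda\ge0$ and $y\ge1$:
\begin{equation}\label{tangent}
f(\Lambda/w)\ \ge\ \frac{w\,(\ln(1/w)-3)}{\max\{\Lambda,1/4\}}
\ \ge\ w\,(\ln(1/w)-3)\,\frac{2y-\Lambda}{y^2}.
\end{equation}
A standard construction allows us to assume regularity.

\begin{lem}\label{reg}
If $G$ has maximum degree at most $d$ and girth greater than $g$, then some
$d$-regular graph $G^*$ of girth greater than $g$ satisfies
$\alpha(G^*)/|V(G^*)|\le\alpha(G)/|V(G)|$.
\end{lem}

\begin{proof}
Take a $|V(G)|$-regular bipartite graph $B$ of girth greater than $g$, and
properly color its edges with the vertices of $G$. Place a copy of $G$ at
every vertex of $B$. For each edge of $B$ whose color $v$ has degree less
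than $d$, join the two corresponding copies of $v$. A cycle using new edges
projects to a closed non-backtracking walk in $B$, so it is longer than $g$.
All degrees below $d$ grow by one, and the independence ratio does not grow.
Now repeat.
\end{proof}

\section{Summary of Prior and New Results}

Goedgebeur and Radziszowski \cite{GR} bounded $R(3,k)$ from above for six
values of $k$ between 10 and 16. They combined computer enumerations with the
method of Graver and Yackel \cite{GY}, which averages the number of edges of
$G_{\{v\}}$ over $v$. Two of their bounds were later lowered:
$R(3,10)\le41$ by Angeltveit \cite{An}, and $R(3,16)\le97$ by
Backelin \cite{Ba}. The survey \cite{Ra} records the small cases.

For general $k$, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that
$R(3,k)=O(k^2/\ln k)$, and Kim \cite{Kim} showed that this order is correct.
The best lower bound is $(1/2-o(1))k^2/\ln k$, by Hefty, Horn, King and
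Pfender \cite{HHKP}. Using the same averaging as in \cite{GY}, Shearer
\cite{Sh1} proved that triangle-free graphs of order $n$ and average degree
$d$ have $\alpha(G)\ge nf(d)$. This gives
$$R(3,k)\le\frac{k^2}{\ln k-1-o(1)}.$$
His refinement \cite{Sh2} changes only the constant in the denominator. As
far as we know, this is still the best upper bound for large $k$.

We replace that constant by a positive term tending to infinity.
Theorem~\ref{main} shows that triangle-free graphs of order $n$ and maximum
degree at most $d$ satisfy
$$\alpha(G)\ge\frac nd\big(\ln d+10^{-9}\ln\ln\ln d\big)$$
for large $d$, and Theorem~\ref{ramsey} deduces the bound in the abstract.
In particular, for every constant $C$ we have $R(3,k)<k^2/(\ln k+C)$ for all
large $k$.

Section~\ref{alg} describes two random procedures. The first is the greedy
algorithm in rounds, as analyzed by Lauer and Wormald \cite{LW}, followed by
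the two-for-one exchanges familiar from local search \cite{ARW}. The second
inserts a vertex and rescales the surviving weights so that their
expectations are preserved. This device goes back to Johansson \cite{Jo},
and we use it much as in \cite{MS}, which is the work closest to ours.
Section~\ref{special} treats graphs of large girth and graphs with many
4-cycles. The main new step is in Section~\ref{optimal}. Insertions increase
the expected weight of a short cycle only when two of its vertices have
common neighbors. Inserting these two vertices one after the other is then
unusually cheap, and the saving pays for the increase. In Section~\ref{end}
this leaves us with a graph of large girth.

Our result has two limitations. It applies only to extremely large $k$, so
it improves none of the numerical bounds in \cite{GR,An,Ba}. It also falls
short of the conjecture $R(3,k)=(1/2+o(1))k^2/\ln k$, since the leading
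constant remains 1. The exchange procedure is a local algorithm, and by a
theorem of Rahman and Vir\'ag \cite{RV} no local algorithm improves that
constant on graphs of large girth.

\section{Algorithms}\label{alg}

\subsection*{Greedy Method with Exchanges}

Let $H$ be a $\Delta$-regular triangle-free graph with $\Delta$ large. Put
$$\lambda=\ln\Delta,\quad T=\lfloor\lambda(\lambda-1)\rfloor,\quad
\rho=\frac1{\lambda\Delta},\quad q_i=1-(i-1)\rho,\quad
\ell_i=\rho\, q_i^{1-\Delta}.$$
For $i\le T$ we have $\ell_i=(1+o(1))\rho e^{(i-1)/\lambda}$, and hence
$\sum_{i=1}^T\ell_i=1/e+o(1)$. Independently, give each vertex the label
$i\in\{1,\dots,T\}$ with probability $\ell_i$, and the label $\infty$
otherwise. In round $i$, \emph{accept} every vertex with label $i$ none of
whose neighbors was accepted in an earlier round. The accepted vertices with
no accepted neighbor form an independent set $I_0$.

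Call $y\in N(u)$ a \emph{spare} of $u$ if $y$ has label $\infty$ and no
neighbor of $y$ other than $u$ is accepted. Let $\Omega$ consist of the
accepted vertices with exactly two spares. Their pairs of spares are
disjoint. Define a graph $H'$ on $\Omega$ by joining $u$ and $u'$ when a
spare of $u$ is adjacent to a spare of $u'$. If $X$ is independent in $H'$,
then deleting $X$ from $I_0$ and adding the $2|X|$ spares gives an
independent set of $H$. Thus
\begin{equation}\label{swap}
\alpha(H)\ge|I_0|+\alpha(H').
\end{equation}

\subsection*{Weighted Insertion Method}

Let $G$ be triangle-free and $d$-regular. All statements about this method
assume that $d$ exceeds an absolute constant. Put
$$L=\ln d,\qquad s=(\ln L)^{1/60},\qquad \varepsilon=s^{-40},\qquad
\eta=L^{-1/2},\qquad p=600,$$
$$a_0=10^{-7}\ln s,\qquad r_0=s/4,\qquad r_1=L+a_0.$$
A cycle is \emph{short} if its length is at most $s^2$. For
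$r_0\le r\le r_1$ define
$$\omega(r)=\frac1r+{\bf 1}[r\le4s^{60}],\qquad
a(r)=a_0+s^{-60}\int_r^{r_1}\omega(x)\,dx,$$
so that $a_0\le a(r)\le a_0+6$. We also need the convex function
$$h(z)=\begin{cases}1+2z/s&\text{if }z\le0,\\
1+s^2z+2z^2&\text{if }z\ge0.\end{cases}$$

A \emph{state} consists of a number $r\in[r_0,r_1]$, an independent set $I$,
weights $w_v\ge0$ that vanish outside $G_I$, and numbers $t_v\ge1$ and
$z_v\ge-2$ for all vertices $v$. For a vertex $v$ and a short cycle $C$, put
$$b_v=2r(1+z_v)+1+\frac1p,\qquad
\chi_v=\big(w_v\,t_v^{\varepsilon}\,e^{rh(z_v)-a(r)}\big)^p,\qquad
\nu(C)=\frac1\eta\prod_{v\in C}\frac{w_v}{t_v}.$$
The \emph{value} of the state is
\begin{equation}\label{value}
\Phi=|I|+\sum_vw_v\Big(b_v-\frac{\chi_v}p\Big)-r\sum_vw_v\Lambda_v
-\sum_{C\text{ short}}\nu(C).
\end{equation}

Informally, the typical vertex has $w_v\approx e^{-r}$ and
$\Lambda_v\approx1$, and the two middle terms estimate $\alpha(G_I)$.
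Raising $t_v$ discounts the cycles through $v$ at a small price. The variable
$z_v$ accommodates vertices of atypical weighted degree.

Let $\pi_y\ge0$ be numbers of total at most $s^{-3}$, supported on vertices
$y$ of $G_I$ with $z_y\le2$. An \emph{insertion with law $\pi$} selects at
most one vertex, namely $y$ with probability $\pi_y$. The selected vertex, if
any, is added to $I$, and the weights on its closed neighborhood become zero.
Every other weight $w_x$ is divided by $1-\pi(N(x))$, also when no vertex is
selected. The numbers $r,t_v,z_v$ do not change. Define
$$c_y=\sum_{x\in N(y)}w_x\chi_x,\qquad
g_y=\sum_{C\text{ short}}\nu(C)\max\{|C\cap N(y)|-1,\,0\},$$
$$\gamma_y=1-c_y-2g_y-13rw_y.$$

\begin{lem}\label{move}
In any state, an insertion with law $\pi$ changes $\Phi$ in expectation by at
least
$$\sum_y\pi_y\gamma_y-(p+1)\sum_xw_x\chi_x\,\pi(N(x))^2.$$
\end{lem}

\begin{proof}
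Write $\beta_x=\pi(N(x))$, and let $w'$ be the new weights. The expected
increase of $|I|$ is $\sum_y\pi_y$. Since
$\E w'_x=w_x-w_x\pi_x/(1-\beta_x)$, and $b_x\le6r+2$ when $\pi_x>0$, the sum
$\sum w_xb_x$ loses at most $13r\sum\pi_yw_y$ in expectation.
The expectation of $w_x\chi_x$ is multiplied by at most
$$(1-\beta_x)^{-p}\le1+p\beta_x+p(p+1)\beta_x^2,$$
and $\sum_xw_x\chi_x\beta_x=\sum_y\pi_yc_y$.

Adjacent vertices $x,x'$ have disjoint neighborhoods, so
$$\E\,w'_xw'_{x'}\le w_xw_{x'}
\frac{1-\beta_x-\beta_{x'}}{(1-\beta_x)(1-\beta_{x'})}\le w_xw_{x'}.$$
Hence $\sum w_v\Lambda_v$ does not grow in expectation.

Finally, for a short cycle $C$ put
$\xi=\sum_y\pi_y\max\{|C\cap N(y)|-1,0\}$. The probability that no neighbor of
a vertex of $C$ is selected equals
$1-\sum_{x\in C}\beta_x+\xi\le\prod_{x\in C}(1-\beta_x)+\xi$.
The product is at least $1/2$, so the expectation of $\nu(C)$ is multiplied by
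at most $1+2\xi$. Adding these estimates proves the lemma.
\end{proof}

\section{Lower Bounds on $\alpha(G)$ in Two Special Cases}\label{special}

\begin{thm}\label{girth}
Let $\Delta$ be a sufficiently large integer. If $H$ has order $n$, maximum
degree at most $\Delta$ and girth greater than $4\ln^2\Delta$, then
$$\alpha(H)\ge\frac n\Delta\Big(\ln\Delta+\frac{\ln\ln\Delta}{300}\Big).$$
\end{thm}

\begin{proof}
By Lemma~\ref{reg} we may assume that $H$ is $\Delta$-regular. Run the greedy
method with exchanges. Each event considered below depends only on the labels
in one ball of radius $T+5$. Such a ball is a tree, so we may compute
probabilities in the $\Delta$-regular tree.

For an edge $xv$, delete that edge and run the rounds on the component of
$x$. Let $\tau(x,v)$ be the round in which $x$ is accepted there, or $\infty$
if there is none. Until $v$ is accepted, the branches at $v$ evolve as if
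they were separate. By induction on $i\le T$, we therefore have
$$\Pr(\tau(x,v)=i)=\ell_iq_i^{\Delta-1}=\rho.$$
A vertex with label $i$ lies in $I_0$ if all its neighbors have $\tau>i$.
Since $\ell_iq_{i+1}^{\Delta}\ge\rho(1-2/\lambda)$, we get
\begin{equation}\label{I0}
\E|I_0|\ge nT\rho(1-2/\lambda)\ge(\lambda-4)n/\Delta.
\end{equation}

A vertex $u$ is accepted in round $i$ with probability
$\ell_iq_i^\Delta=\rho q_i$. Given this event, its $\Delta$ branches are
independent. As $(1-T\rho)^\Delta=(e+o(1))/\Delta$, each neighbor is a spare
of $u$ with conditional probability
$$(1-1/e+o(1))(1-T\rho)^{\Delta-1}/q_i=(e-1+o(1))/\Delta.$$
A Poisson variable with mean $e-1$ equals 2 with probability greater than
$1/4$. Thus $\E|\Omega|\ge n\lambda/(5\Delta)$.

An edge of $H'$ comes from a path $u,y,y',u'$ in which $y$ and $y'$ have label
$\infty$. It requires $\tau(u,y)$ and $\tau(u',y')$ to be finite, and $\tau$
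to be infinite on the other $2\Delta-4$ branches at $y$ and $y'$. This has
probability at most $(\lambda/\Delta)^2(3/\Delta)^2$. There are at most
$n\Delta^3/2$ paths, so the expected degree sum of $H'$ is at most
$9n\lambda^2/\Delta$.

A triangle in $H'$ would give a cycle of length at most 9 in $H$, so $H'$ is
triangle-free. Apply Theorem~\ref{ms} and (\ref{tangent}) to $H'$, with all
weights $1/(45\lambda)$ and $y=1$. Taking expectations gives
$$\E\,\alpha(H')\ge\frac{\ln(45\lambda)-3}{45\lambda}
\Big(\frac{2n\lambda}{5\Delta}-\frac{n\lambda}{5\Delta}\Big)
\ge\frac{n\ln\lambda}{225\Delta}.$$
Together with (\ref{swap}) and (\ref{I0}), this proves the theorem.
\end{proof}

\begin{lem}\label{dense}
Let $G$ be triangle-free and $d$-regular, of order $n$, with $d\ge e^3$. If
its adjacency matrix $A$ has $\tr A^4=\theta nd^3$, then
$\alpha(G)\ge(\ln d-3)(1+\theta/10)\,n/d$.
\end{lem}

\begin{proof}
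Mark each vertex independently with probability $1/(4d)$, and let $U$ be the
set of vertices with no marked neighbor. Give the vertices of $U$ weight $1/d$
and the others weight 0. Put $q=(1-1/(4d))^d\in[3/4,4/5]$.
Then $\E|U|=qn$. Adjacent vertices have disjoint neighborhoods, so
$\E\sum_{v\in U}\Lambda_v=q^2n$.

If $y,y'\in N(v)$ have $j$ common neighbors, where $y=y'$ is allowed, then
$v,y,y'$ all lie in $U$ with probability
$q^3(1-1/(4d))^{-j}\ge q^3(1+j/(4d))$. The sum of $j$ over all ordered triples
$(v,y,y')$ is $\tr A^4$. Hence
$\E\sum_{v\in U}\Lambda_v^2\ge q^3n(1+\theta/4)$, and so
$$\E\sum_{v\in U}(\Lambda_v-q)^2\ge q^3n\theta/4\ge n\theta/10.$$
For $0\le\Lambda\le1$ we have
$$\frac1{\max\{\Lambda,1/4\}}\ge\frac{2q-\Lambda}{q^2}+(\Lambda-q)^2.$$
Indeed, $1/\Lambda-(2q-\Lambda)/q^2=(\Lambda-q)^2/(\Lambda q^2)$, and for
$\Lambda<1/4$ the right side is less than 4. Now apply Theorem~\ref{ms} and
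the first inequality of (\ref{tangent}) to the graph induced by $U$, and take
expectations.
\end{proof}

\section{Optimal States}\label{optimal}

We return to the weighted insertion method. A state is \emph{optimal} if it
maximizes $\Phi$ over all states, including all choices of $r$ and $I$.

Optimal states exist. The term $w_v(b_v-\chi_v/p)$ is positive only if
$w_v\le(pb_v)^{1/p}e^{a(r)-rh(z_v)}$. It is therefore bounded above, and its
upper limit as $w_v\to0$ is at most 0, uniformly in the other variables. It
tends to $-\infty$ if $w_v$, $t_v$ or $z_v$ tends to infinity while $w_v$
stays away from 0. The last two terms of (\ref{value}) are nonpositive. So we
may take a maximizing sequence, pass to a subsequence, and replace the weights
that tend to 0 by 0.

Fix an optimal state, and let $W$ be the set of vertices of positive weight.
For $v\in W$ put
$$m_v=\frac1{w_v}\sum_{C\ni v}\nu(C),\qquad
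\zeta_v=\Big(1+\frac1p\Big)(\chi_v-1)+m_v.$$

\begin{lem}\label{first}
Every $v\in W$ satisfies the following.
\begin{itemize}
\item[\rm(a)] $\Lambda_v=1+z_v-\zeta_v/(2r)\le1+z_v+1/r$.
\item[\rm(b)] $m_v\le\varepsilon\chi_v$.
\item[\rm(c)] $\chi_v=s$ if $z_v<0$, \ $2/s^2\le\chi_v\le s$ if $z_v=0$, \ and
$\chi_v=2/(s^2+4z_v)$ if $z_v>0$.
\item[\rm(d)] $w_v\le e^{-r/2}$.
\end{itemize}
\end{lem}

\begin{proof}
The derivative of $\Phi$ in $w_v$ is $b_v-(1+1/p)\chi_v-2r\Lambda_v-m_v$. It
vanishes and $\zeta_v\ge-2$, which gives (a). The derivative in $\ln t_v$ is
$w_v(m_v-\varepsilon\chi_v)$, which gives (b).
We have $z_v>-2$, since otherwise $b_v<0$ and setting $w_v=0$ would increase
$\Phi$. The one-sided derivatives in $z_v$ are $rw_v(2-\chi_vh'_\pm(z_v))$, so
$2/h'_+(z_v)\le\chi_v\le2/h'_-(z_v)$. This is (c).
Finally, $\chi_v\le s$ and $h(z_v)\ge1-4/s$ give
$w_v\le s^2e^{-r(1-4/s)}\le e^{-r/2}$.
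\end{proof}

Let $F=\{v\in W:z_v\le2\}$. By Lemma~\ref{first}, the vertices of $F$ have
$\Lambda_v\le4$ and $\chi_v\ge s^{-2}$. Put
$$\kappa(v,y)=\sum_{x\in N(v)\cap N(y)}w_x\chi_x.$$
This is the amount by which inserting $v$ lowers $c_y$ for $y\notin N[v]$.

\begin{lem}\label{two}
Let $v\in F$, and let $\pi\ge0$ be supported on $F\setminus N[v]$ with total at
most $s^{-3}$. Then
$$\gamma_v+\sum_y\pi_y\big(\gamma_y+\kappa(v,y)\big)
\le(p+1)\sum_xw_x\chi_x\,\pi(N(x))^2.$$
In particular, $\gamma_v\le0$.
\end{lem}

\begin{proof}
Perform the insertion that selects $v$ with a small probability $\sigma$. By
Lemma~\ref{move} its expected gain is at least $\sigma\gamma_v-O(\sigma^2)$.
If $v$ is selected, follow it by an insertion with law $\pi$. At that moment
the weights on $N[v]$ are zero and the others are unchanged. So for
$y\notin N[v]$, the number $c_y$ has dropped by $\kappa(v,y)$ and $g_y$ has not
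grown, and we apply Lemma~\ref{move} again. By optimality the total expected
gain is at most 0. Divide by $\sigma$ and let $\sigma\to0$.
\end{proof}

The next lemma says that the terms $g_v$ in the inequalities $\gamma_v\le0$
can be dropped on average.

\begin{lem}\label{key}
We have
$$w(F)-\sum_{v\in W}w_v\chi_v\Lambda_v\le
s^{-68}\omega(r)\,w(F)+s^{-38}\,w(W\setminus F).$$
\end{lem}

\begin{proof}
Define a matrix $K$ on $F$ by $K(v,v)=0$ and
$$K(v,y)=\frac1{\varepsilon s^3w_v}\sum_{C\subseteq F,\ C\ni v,y}\nu(C)
\qquad(v\ne y).$$
Since $m_v\le\varepsilon s$, its row sums are at most 1. Also $w_vK(v,y)$ is
symmetric. Both properties pass to $K^2$, and $K$ is a self-adjoint
contraction for the inner product
$\langle\varphi,\psi\rangle=\sum_{v\in F}w_v\varphi(v)\psi(v)$.

Choose $Q\in\{K,K^2\}$ so as to maximize
$$S(Q)=\sum_{v\ne y}w_vQ(v,y)\kappa(v,y),$$
and call the maximum $S$. Put $S_0=\sum_{v\in F}w_vK^2(v,v)c_v$. If $\varphi_x$
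is the indicator of $N(x)\cap F$, then
\begin{equation}\label{square}
\sum_xw_x\chi_x\|Q\varphi_x\|^2\le\sum_xw_x\chi_x\|K\varphi_x\|^2
=S(K^2)+S_0\le S+S_0.
\end{equation}

Let $P=4\varepsilon s^5=4s^{-35}$ and $\Gamma=\sum_{v\in F}w_v\gamma_v$. Apply
Lemma~\ref{two} with $\pi_y=PQ(v,y)$ for $y\in F\setminus N[v]$, multiply by
$w_v$, and sum over $v\in F$. We have $\gamma_y\le0$ and
$\sum_vw_vQ(v,y)\le w_y$, and $\kappa(v,y)=0$ for adjacent $v,y$. With
(\ref{square}) this gives $(1+P)\Gamma+PS\le(p+1)P^2(S+S_0)$. Therefore
\begin{equation}\label{Gamma}
\Gamma\le-PS/4+(p+1)P^2S_0.
\end{equation}

We now bound $S_0$. A short cycle in $F$ through $y$ and $v$ consists of two
paths from $y$ to $v$. Their lengths can be chosen in at most $s^4$ ways, and
$\Lambda\le4$ on $F$. Hence
$$K(y,v)\le\frac{s^4\,4^{s^2}}{\eta\varepsilon s^3}\,w_v\le Le^{-r/2}.$$
So $K^2(v,v)\le\min\{1,Le^{-r/2}\}\le\omega(r)$, because $L=e^{s^{60}}$.
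Since $c_v\le4s$ on $F$, we get $S_0\le4s\,\omega(r)w(F)$.

Next we bound $2\sum_{x\in F}w_xg_x$. Use $\max\{j-1,0\}\le\binom j2$ and
$\chi_x\ge s^{-2}$ on $F$. The cycles contained in $F$ then contribute at most
$$2s^2\sum_{C\subseteq F}\nu(C)\sum_{\{v,y\}\subseteq C}\kappa(v,y)
=\varepsilon s^5S(K)\le PS/4.$$
Any other short cycle $C$ in $W$ satisfies
$$\sum_xw_x|C\cap N(x)|=\sum_{y\in C}\Lambda_y
\le s^2\sum_{y\in C\setminus F}(z_y+2).$$
For $y\in W\setminus F$, Lemma~\ref{first} gives
$m_y(z_y+2)\le\varepsilon/2$. So these cycles contribute at most
$\varepsilon s^2w(W\setminus F)$.

Substituting into (\ref{Gamma}), and using Lemma~\ref{first}(d), we obtain
$$\sum_{v\in F}w_v(1-c_v)\le
\big(13re^{-r/2}+64(p+1)s^{-69}\omega(r)\big)w(F)+s^{-38}w(W\setminus F).$$
The coefficient of $w(F)$ is at most $s^{-68}\omega(r)$, since $r\ge s/4$.
Finally, $\sum_{v\in F}w_vc_v\le\sum_{x\in W}w_x\chi_x\Lambda_x$.
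\end{proof}

\begin{thm}\label{bottom}
Some optimal state has $r=r_0$.
\end{thm}

\begin{proof}
If $W$ is empty, then $\Phi$ does not depend on $r$. Suppose that $W$ is
nonempty and $r>r_0$. By optimality, the left derivative
$$\Phi'=\sum_{v\in W}w_v\Big(2(1+z_v)-\Lambda_v-\chi_vh(z_v)
-s^{-60}\omega(r)\chi_v\Big)$$
of $\Phi$ in $r$ is nonnegative. We show that it is negative.

By Lemma~\ref{first}(a), with the subscript $v$ omitted,
$$2(1+z)-\Lambda-\chi h(z)+\chi\Lambda-1
=z+\chi\big(1+z-h(z)\big)-\frac{(\chi-1)\zeta}{2r}.$$
By Lemma~\ref{first}(c), the expression $z+\chi(1+z-h(z))$ equals $(s-1)z$ for
$z\le0$, and $-(s^2-2)z/(s^2+4z)$ for $z>0$. It is thus never positive, and it
is at most $-3/2$ outside $F$. Furthermore,
$(\chi-1)\zeta\ge-\varepsilon^2/4$. This is clear for $\chi\ge1$, and for
$\chi<1$ Lemma~\ref{first}(b) gives
$(\chi-1)\zeta\ge(1-\chi)^2-\varepsilon(1-\chi)$.

Add and subtract $\sum_Ww_v\chi_v\Lambda_v-w(F)$ in $\Phi'$, and apply
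Lemma~\ref{key}. As $\chi_v\ge s^{-2}$ on $F$, we get
$$\Phi'\le w(F)\Big(\frac{\varepsilon^2}{8r}+(s^{-68}-s^{-62})\omega(r)\Big)
+w(W\setminus F)\Big(\frac{\varepsilon^2}{8r}-\frac12+s^{-38}\Big).$$
Both brackets are negative, since $\varepsilon^2=s^{-80}$ and
$\omega(r)\ge1/r$. This is a contradiction.
\end{proof}

\section{$R(3,k)\le k^2/(\ln k+10^{-9}\ln\ln\ln k)$}\label{end}

\begin{lem}\label{valid}
Every state has $\Phi\le\alpha(G)$.
\end{lem}

\begin{proof}
By Theorem~\ref{bottom} it suffices to consider an optimal state with
$r=r_0=s/4$, and to show that $\Phi-|I|\le\alpha(G_I)$. Write $a=a(r_0)$ and
$M=w(W)$. We may assume that $M>0$.

No $v\in W$ has $z_v<0$, for then $\chi_v=s$ and Lemma~\ref{first}(a) would
give $\Lambda_v<0$. Substitute $b_v=(1+1/p)\chi_v+2r\Lambda_v+m_v$ into
(\ref{value}). Since $m_v\le1$, we get
\begin{equation}\label{upper}
\Phi-|I|\le\sum_{v\in W}w_v(r\Lambda_v+\chi_v+1)
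\le\sum_{v\in W}w_v(r+rz_v+\chi_v+2).
\end{equation}

For $v\in W$ put
$$y_v=1+z_v,\qquad \mu_v=\frac{2y_v-\Lambda_v}{y_v^2},\qquad
u_v=\mu_v\big(r(h(z_v)-y_v^2)+\varepsilon\ln t_v\big).$$
Lemma~\ref{first}(a) shows that $1/(2y_v)\le\mu_v\le2$ and
$\mu_vry_v^2=r\Lambda_v+\zeta_v$. Call $v$ \emph{light} if $z_v\le1/s$ and
$\varepsilon\ln t_v\le s^2$. From $h(z_v)-y_v^2=(s^2-2)z_v+z_v^2$ we obtain
\begin{equation}\label{u}
u_v\ge rz_v/2\ \text{ for all }v\in W,\qquad
u_v\ge s^2/12\ \text{ if $v$ is not light.}
\end{equation}
We have $\ln(1/w_v)=rh(z_v)+\varepsilon\ln t_v-a-(\ln\chi_v)/p$. Apply
(\ref{tangent}) with $y=y_v$, and use $\zeta_v\ge\chi_v+\chi_v/p-2$ and
$\mu_v\ln\chi_v\le\chi_v/2+1$. This gives
\begin{align*}
f(\Lambda_v/w_v)/w_v
&\ge r\Lambda_v+\zeta_v+u_v-\mu_v\big(a+3+(\ln\chi_v)/p\big)\\
&\ge(r\Lambda_v+\chi_v+1)+\frac{\chi_v}{2p}+u_v-2a-10.
\end{align*}
By Theorem~\ref{ms} and (\ref{upper}) we are done unless
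$$\sum_{v\in W}w_v\Big(\frac{\chi_v}{2p}+u_v\Big)<(2a+10)M.$$
Assume this. By (\ref{u}), the vertices that are not light have total weight
at most $M/s$, and (\ref{upper}) yields
\begin{equation}\label{upper2}
\Phi-|I|\le M\big(r+2+2p(2a+10)\big).
\end{equation}

Define $D$ by $\ln D=r-a-(\ln s)/p$. Since $\chi_v\le s$ and $h(z_v)\ge1$, all
weights are at most $1/D$. Keep each light vertex $v$ independently with
probability $Dw_v$. The expected number of kept vertices is at least
$DM(1-1/s)$.

A light vertex has $\Lambda_v\le1+2/r$. By the Chernoff bound, it has more than
$\Delta=\lceil D(1+3/r)\rceil$ kept neighbors with probability at most
$\exp(-D/(10r^2))\le1/s$. This event is independent of whether $v$ is kept.
Light vertices also have $t_v\le e^{s^{42}}$, and
$\sum_C\nu(C)\le\sum_vw_vm_v\le M$. Hence the expected number of kept short
cycles is at most
$$D^{s^2}e^{s^{44}}\eta M\le\exp\big(s^3+s^{44}-s^{60}/2\big)M\le DM/s.$$

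Delete the vertices with more than $\Delta$ kept neighbors, and one vertex
from each short cycle. For some outcome, this leaves an induced subgraph of
$G_I$ with at least $DM(1-3/s)$ vertices, maximum degree at most $\Delta$, and
girth greater than $s^2\ge4\ln^2\Delta$. We have $\ln\ln\Delta\ge\ln s-3$, so
Theorem~\ref{girth} gives
$$\alpha(G_I)\ge M\Big(1-\frac5r\Big)\Big(\ln D+\frac{\ln s-3}{300}\Big)
\ge M\Big(r-a+\frac{\ln s}{600}-O(1)\Big).$$
This exceeds the right side of (\ref{upper2}), because
$(4p+1)a\le(\ln s)/4000+O(1)$.
\end{proof}

\begin{thm}\label{main}
For all sufficiently large integers $d$, every triangle-free graph $G$ of order
$n$ and maximum degree at most $d$ satisfies
$$\alpha(G)\ge\frac nd\big(\ln d+10^{-9}\ln\ln\ln d\big).$$
\end{thm}

\begin{proof}
By Lemma~\ref{reg} we may assume that $G$ is $d$-regular. Since
$a_0\ge10^{-9}\ln\ln\ln d$, it is enough to show that
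$\alpha(G)\ge(L+a_0)n/d$. Let $A$ be the adjacency matrix of $G$, and write
$\tr A^4=\theta nd^3$. If $\theta>L^{-2/3}$, then Lemma~\ref{dense} gives the
claim.

Otherwise, take the state with $r=r_1$, $I=\emptyset$, and $w_v=1/d$, $t_v=1$,
$z_v=0$ for all $v$. Then $\Lambda_v=\chi_v=1$. For $j\ge4$, the number of
$j$-cycles is at most $\tr A^j\le d^{j-4}\tr A^4$. Hence
$$\sum_{C\text{ short}}\nu(C)\le\frac{s^2\theta}{\eta}\cdot\frac nd\le\frac nd.$$
The value of this state is therefore at least
$(2r_1+1-r_1-1)n/d=(L+a_0)n/d$, and Lemma~\ref{valid} completes the proof.
\end{proof}

\begin{thm}\label{ramsey}
For all sufficiently large $k$,
$$R(3,k)\le\frac{k^2}{\ln k+10^{-9}\ln\ln\ln k}.$$
\end{thm}

\begin{proof}
Let $B$ denote the denominator, and let $G$ be a triangle-free graph of order
$n=R(3,k)-1$ with $\alpha(G)\le k-1$. Its neighborhoods are independent, so all
degrees are less than $k$. Theorem~\ref{main} with $d=k$ gives $nB/k\le k-1$.
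Thus $R(3,k)\le k^2/B-k/B+1\le k^2/B$.
\end{proof}

We have not tried to optimize the constant $10^{-9}$. Theorem~\ref{girth}
suggests that $\ln\ln\ln k$ might be replaced by $\ln\ln k$, but we could not
prove this. Lemma~\ref{dense} only lets us assume that $\theta$ is a negative
power of $\ln d$, and so the graph of large girth found in Lemma~\ref{valid}
has degree less than $\ln d$.

\end{document}
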